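\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}

\title{\scshape Non-Classical Divergence of the Susceptibility in One-Dimensional Long-Range Ising Models and the Spin Boson Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study the continuous one-dimensional Ising model which represents the spin boson model, and its lattice counterpart. For interactions decaying like $|t|^{-1-s}$, we prove that the magnetic susceptibility diverges at the critical coupling with exponent at least $4s/(1+2s)$. This exceeds the classical value one in the whole range $1/2<s<1$. At $s=1/2$ we prove that a logarithmic correction is present. No parameter is assumed to be small. Both statements follow from a bound for arbitrary integrable ferromagnetic interactions, which rests on a new inequality for three random currents.
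\end{abstract}

\section{Introduction and Results}\label{sec:intro}

A two-level system coupled to a massless bosonic field can be described in imaginary time by an Ising model on the real line with a long-range interaction \cite{EL,SD,Spohn}. Hasler, Hinrichs and Siebert \cite{HHSb} proved that the susceptibility of this model is finite at small coupling, and used this to construct ground states of the infrared singular spin boson Hamiltonian \cite{HHSa,HHSc}. At large coupling there is long range order and no ground state \cite{BHKP}. The susceptibility $\chi$ therefore diverges at a critical coupling $\lambda_c$. This paper is about the rate of that divergence.

For an interaction decaying like $|t|^{-1-s}$ with $0<s<1$, one expects $\chi(\lambda)\approx(\lambda_c-\lambda)^{-\gamma}$. Fisher, Ma and Nickel \cite{FMN} predicted that $\gamma$ has its classical (mean-field) value $1$ for $s<1/2$, that there is a logarithmic correction at $s=1/2$, and that $\gamma>1$ for $s>1/2$. The same picture is expected for the sub-Ohmic spin boson model, and it is well supported numerically \cite{WRVB,Zheng}. For Dyson's lattice model \cite{Dyson}, the classical half of the prediction was proved by Aizenman and Fern\'andez \cite{AF}, building on \cite{Aiz,AG}. In the other half, Slade \cite{Slade} obtained $\gamma>1$, with its first order expansion, for a weakly coupled $\varphi^4$ model with $s-1/2$ sufficiently small. For Ising spins and $1/2\le s<1$, we know of no earlier lower bound beyond the classical one, $\chi(\lambda)\ge c(\lambda_c-\lambda)^{-1}$. We prove that the divergence is strictly faster throughout this range.

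We use the model of \cite{HHSb}. Let $(X(t))_{t\in\R}$ be the stationary Markov process on $\{-1,1\}$ which changes sign at rate one. Let $W:\R\to[0,\infty)$ be continuous, even, integrable and not identically zero. For $\lambda\ge0$ and a compact interval $I$, put
\begin{equation}\label{eq:model}
\langle F\rangle_{\lambda,I}=\frac{\E[Fe^{\lambda U_I}]}{\E[e^{\lambda U_I}]},\qquad U_I=\int_I\int_I W(t-t')X(t)X(t')\,dt\,dt'.
\end{equation}
The susceptibility and the critical coupling are
\begin{gather}
\chi_T(\lambda)=\frac1{2T}\Big\langle\Big(\int_{-T}^TX(t)\,dt\Big)^2\Big\rangle_{\lambda,[-T,T]},\qquad \chi(\lambda)=\lim_{T\to\infty}\chi_T(\lambda),\label{eq:chi}\\
\lambda_c=\sup\{\lambda\ge 0:\chi(\lambda)<\infty\}.\notag
\end{gather}
The limit exists in $[1,\infty]$ by Proposition~\ref{prop:cont}. One has $\lambda_c>0$ by \cite{HHSb}. If $W(t)\ge c(1+t^2)^{-1}$ for some $c>0$, then $\lambda_c<\infty$ by \cite{BHKP}. Our main result is the following.

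\begin{theorem}\label{thm:power}
Let $\frac12\le s<1$. Assume that $W(t)=O(|t|^{-1-s})$ as $|t|\to\infty$ and that $\lambda_c<\infty$. Then there is a $c>0$ such that for all $\lambda\in[\lambda_c/2,\lambda_c)$
\[
\chi(\lambda)\ge
\begin{cases}
c\,(\lambda_c-\lambda)^{-\frac{4s}{1+2s}}&\text{if }s>\frac12,\\[1ex]
c\,(\lambda_c-\lambda)^{-1}\Big(\ln\dfrac{\lambda_c}{\lambda_c-\lambda}\Big)^{1/4}&\text{if }s=\frac12.
\end{cases}
\]
\end{theorem}

This is a special case of a bound which needs no assumption on the decay of $W$. Define
\begin{equation}\label{eq:B}
\Phi(L)=\int_\R\min\{|t|,L\}\,W(t)\,dt,\qquad
\cB(\lambda,y)=\int_0^\infty\frac{dL}{(1+\lambda\Phi(L)+L/y)^2}.
\end{equation}

\begin{theorem}\label{thm:general}
If $\lambda_c<\infty$, then for all $\lambda\in(0,\lambda_c)$
\begin{equation}\label{eq:general}
(\lambda_c-\lambda)\,\chi(\lambda)\ge\frac{\lambda^{1/4}}{6\|W\|_1^{3/4}}\,\cB\big(\lambda_c,\chi(\lambda)\big)^{1/4}.
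\end{equation}
In particular, if $\int_0^\infty(1+\Phi(L))^{-2}dL=\infty$, then $(\lambda_c-\lambda)\chi(\lambda)\to\infty$ as $\lambda\uparrow\lambda_c$.
\end{theorem}

The same holds on the lattice. Given $K\ge0$ and a nonzero summable sequence $w=(w_k)_{k\ge1}$ with $w_k\ge0$, consider the couplings
\begin{equation}\label{eq:J}
J_{uv}=K\one\{|u-v|=1\}+\lambda w_{|u-v|},\qquad u,v\in\Z,\ u\ne v,
\end{equation}
and set
\begin{equation}\label{eq:Bw}
\|w\|=\sum_{k\ge1}w_k,\quad \Phi_w(L)=\sum_{k\ge1}\min\{k,L\}w_k,\quad
\cB_w(\lambda,y)=\int_1^\infty\frac{dL}{(1+\lambda\Phi_w(L)+L/y)^2}.
\end{equation}

\begin{theorem}\label{thm:lattice}
Let $\chi(\lambda)=\sum_{a\in\Z}\langle\sigma_0\sigma_a\rangle$ be the susceptibility of the Ising model with couplings \eqref{eq:J} and free boundary conditions, and assume that $\lambda_c=\sup\{\lambda:\chi(\lambda)<\infty\}$ is finite. Then \eqref{eq:general} holds with $\|w\|$ and $\cB_w$ in place of $\|W\|_1$ and $\cB$. If $w_k=O(k^{-1-s})$ with $\frac12\le s<1$, then the bounds of Theorem~\ref{thm:power} hold.
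\end{theorem}

\begin{remark}
For Dyson's model, $K=0$ and $w_k=k^{-1-s}$, the point $\lambda_c$ is the inverse temperature at which spontaneous magnetization sets in \cite{ABF}. Together with \cite{AF}, Theorem~\ref{thm:lattice} shows that for $0<s<1$ the classical law $\chi(\lambda)\asymp(\lambda_c-\lambda)^{-1}$ holds if and only if $s<1/2$.
\end{remark}

\begin{remark}
The function $\Phi(L)$ measures the energy of a reversed domain of length $L$. Its growth compared with $\ln L$ governs the existence of order \cite{Thouless,WLCY}. By Theorem~\ref{thm:general}, its growth compared with $\sqrt L$ bears on the nature of the transition.
\end{remark}

\begin{remark}\label{rem:sharp}
We do not prove that the exponent $\gamma$ exists, and we do not expect our bound to be optimal. With $\varepsilon=2s-1$, the prediction is $\gamma=1+\frac23\varepsilon+O(\varepsilon^2)$, while $\frac{4s}{1+2s}=1+\frac12\varepsilon+O(\varepsilon^2)$. At $s=1/2$ the predicted power of the logarithm is $1/3$. A bound like \eqref{eq:general} with $\cB^{1/3}$ in place of $\cB^{1/4}$ would match both predictions. We have not been able to prove it.
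\end{remark}

The idea of the proof is as follows. The ratio $\chi'/\chi^2$ is essentially the probability that two random currents, starting from the two ends of an edge, avoid each other \cite{Aiz}. Aizenman and Graham \cite{AG} bounded this probability from below in terms of the bubble diagram. We need an upper bound. Its fourth power is controlled by the weight of configurations in which one current avoids two others. We show that each such configuration marks the first entrance of one long connection into another, and there is at most one first entrance.

Bounding a higher moment of an escape probability by a first intersection is an idea of Lawler \cite{Lawler}, who used it for loop-erased random walk. Intersections of currents are also central to the triviality theorems of \cite{ADC,Panis}, which cover $s=1/2$ but concern the four-point function. Non-perturbative results for long-range percolation below its upper critical dimension were obtained by other methods in \cite{Hutchcroft}.

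Section~\ref{sec:sb} translates the result to the spin boson model. Section~\ref{sec:ising} contains the main work, a differential inequality for finite Ising chains which is uniform in the nearest neighbor coupling. We pass to the continuum in Section~\ref{sec:cont} and prove the theorems in Section~\ref{sec:proof}.

\section{The Susceptibility of the Spin Boson Model}\label{sec:sb}

Nothing in this section is used later. On $\mathbb C^2\otimes\mathcal F(L^2(\R^d))$, where $\mathcal F$ denotes the bosonic Fock space, consider
\[
H(g,h)=(\sigma_z+1)\otimes1+1\otimes\mathsf d\Gamma(\omega)+\sigma_x\otimes\big(g(a^*(v)+a(v))+h\big).
\]
We take $\omega(k)=|k|$ and $v(k)=\kappa(k)|k|^{(1+s-d)/2}$ with $0<s<1$. Here $\kappa$ is a real, even, continuous cutoff function of compact support with $\kappa(0)\neq0$. This is the sub-Ohmic model. It is bounded from below, since $\omega^{-1/2}v\in L^2$, and infrared singular, since $\omega^{-1}v\notin L^2$.

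Let $\Omega_\downarrow$ be the ground state of $H(0,0)$. The Feynman--Kac formula of \cite{HHSc} states that
\[
\big(\Omega_\downarrow,e^{-2TH(g,h)}\Omega_\downarrow\big)=\E\Big[\exp\Big(g^2U_{[-T,T]}-h\int_{-T}^TX(t)\,dt\Big)\Big],
\]
where $U$ is defined with
\[
W(t)=\frac12\int_{\R^d}|v(k)|^2e^{-|t|\omega(k)}dk\asymp(1+|t|)^{-1-s}.
\]
The static susceptibility of the spin at zero temperature is therefore
\[
\lim_{T\to\infty}\frac1{2T}\,\partial_h^2\ln\big(\Omega_\downarrow,e^{-2TH(g,h)}\Omega_\downarrow\big)\Big|_{h=0}=\chi(g^2).
\]
It diverges at $g_c=\sqrt{\lambda_c}\in(0,\infty)$. For every $s\in(1/2,1)$ and every cutoff, Theorem~\ref{thm:power} bounds it from below by $c\,(g_c-g)^{-4s/(1+2s)}$ as $g\uparrow g_c$. Hence the quantum phase transition of the spin boson model is not of mean-field type in this range.

\section{A Differential Inequality for the Ising Model}\label{sec:ising}

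Let $\Lambda$ be a finite set with couplings $J_{uv}=J_{vu}\ge0$ for $u\ne v$. For $H\subset\Lambda$, let $\langle\cdot\rangle_H$ be the expectation on $\{-1,1\}^H$ with weight $\exp(\sum_{\{u,v\}\subset H}J_{uv}\sigma_u\sigma_v)$. We write
\[
G_H(x,a)=\langle\sigma_x\sigma_a\rangle_H,\qquad\chi_H(x)=\sum_aG_H(x,a),
\]
with $G_H(x,a)=0$ unless $x,a\in H$. By Griffiths' inequalities \cite{Griffiths}, $G_H$ is nonnegative and increasing in $H$ and in the couplings. We abbreviate $G=G_\Lambda$ and put
\[
V=\sum_{x\in\Lambda}\chi_\Lambda(x),\qquad M=\max_{x\in\Lambda}\chi_\Lambda(x).
\]
The aim of this section is the following estimate.

\begin{proposition}\label{prop:chain}
Let $\Lambda\subset\Z$ be a finite interval with the couplings \eqref{eq:J}, and let $\lambda>0$. Then for every $y\ge M(\lambda)$
\[
\frac1{|\Lambda|}\frac{dV}{d\lambda}\le6\,\|w\|^{3/4}\lambda^{-1/4}\,\frac{y^2}{\cB_w(\lambda,y)^{1/4}}.
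\]
\end{proposition}

\begin{remark}
The right hand side does not involve $K$. As in \cite{HHSb}, this is what makes the continuum limit possible.
\end{remark}

Until Lemma~\ref{lem:escape}, the set $\Lambda$ and the couplings are arbitrary. We first recall the random current representation \cite{GHS,Aiz}. A current on $H\subset\Lambda$ assigns a number $n_{uv}\in\{0,1,\dots\}$ to each pair $\{u,v\}\subset H$. We extend it by zero to all other pairs and denote the set of currents on $H$ by $\cN_H$. The weight and the sources of $n$ are
\[
\rho(n)=\prod_{\{u,v\}}\frac{J_{uv}^{n_{uv}}}{n_{uv}!},\qquad\partial n=\Big\{u:\sum_vn_{uv}\text{ is odd}\Big\}.
\]
Let $Z_H(A)$ be the total weight of all $n\in\cN_H$ with $\partial n=A$, and put $Z_H=Z_H(\emptyset)$ and $Z=Z_\Lambda$. Then $\langle\prod_{x\in A}\sigma_x\rangle_H=Z_H(A)/Z_H$. Sums over currents run over $\cN_\Lambda$ unless stated otherwise.

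A word such as $xu$ or $xuva$ denotes the symmetric difference of the corresponding singletons. Its letters need not be distinct. We write $u\lr v$ in $n$ if $u=v$ or if $u$ and $v$ are joined by a path of pairs on which $n$ is positive. The classes of this relation are the clusters of $n$.

Two elementary facts are used repeatedly. First, if $S$ is a cluster of a sum of currents, then each summand splits into a current on $S$ and a current on $\Lambda\setminus S$, and its weight factorizes. Second, each summand has an even number of sources in $S$. If its sources are given by a word, then an even number of the letters, counted with repetition, lie in $S$. We refer to this as parity.

We need the switching lemma in the form given in \cite[Lemma 2.2]{ADS}.

\begin{lemma}\label{lem:switch}
Let $H,A\subset\Lambda$, let $x,u\in H$, and let $F\ge0$ be a function on $\cN_\Lambda$. Then
\[
\sum_{\substack{m\in\cN_H,\ \partial m=xu\\ \partial n=A}}\rho(m)\rho(n)F(m+n)=
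\sum_{\substack{m\in\cN_H,\ \partial m=\emptyset\\ \partial n=A\triangle xu}}\rho(m)\rho(n)F(m+n)\,\one\{x\lr u\text{ in }(m+n)|_H\},
\]
where $(m+n)|_H$ is the restriction to pairs contained in $H$.
\end{lemma}

Fix an ordered pair $(u,v)$ of distinct sites. For $x,z,a\in\Lambda$ we define a function and a finite measure on $\cN_\Lambda$ by
\begin{align}
f_a^{uv}(m)&=\frac1Z\sum_{\partial n=va}\rho(n)\,\one\{u\nlr v\text{ in }m+n\},\label{eq:f}\\
\nu^{uv}_{x,z}(m)&=\frac{\rho(m)}Z\,\one\{\partial m=xuvz\}\,\one\{x\lr u\text{ and }u\nlr v\text{ in }m\}.\label{eq:nu}
\end{align}
We write $\nu^{uv}_{x,z}[F]=\sum_m\nu^{uv}_{x,z}(m)F(m)$. Further, for $S\subset\Lambda$ let
\[
\mu_{x,u}(S)=\frac1{Z^2}\sum_{\partial m=xu,\ \partial n=\emptyset}\rho(m)\rho(n)\,\one\{S\text{ is the cluster of $u$ in }m+n\}.
\]
Then $\sum_S\mu_{x,u}(S)=G(x,u)$. The next lemma collects standard consequences of these definitions, cf.\ \cite{Aiz}.

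\begin{lemma}\label{lem:basic}
Let $u\ne v$ and $x,z,a\in\Lambda$.
\begin{enumerate}
\item[(i)] $\displaystyle\nu^{uv}_{x,z}[f_a^{uv}]=\sum_{S\not\ni v}\mu_{x,u}(S)\,G_{\Lambda\setminus S}(v,z)\,G_{\Lambda\setminus S}(v,a)$.
\item[(ii)] $\nu^{uv}_{x,z}[1]\le G(x,u)G(v,z)$.
\item[(iii)] With $Y_{uv}(x,a)=\sum_{S\not\ni v}\mu_{x,u}(S)G_{\Lambda\setminus S}(v,a)$, we have
\[
\langle\sigma_x\sigma_a\sigma_u\sigma_v\rangle_\Lambda-G(x,a)G(u,v)=Y_{uv}(x,a)+Y_{uv}(a,x).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $m$ and $n$ contribute to the left hand side, and let $S$ be the cluster of $u$ in $m+n$. It contains $x$ and does not contain $v$. By parity it contains neither $z$ nor $a$. So $m$ and $n$ have sources $xu$ and $\emptyset$ in $S$, and sources $vz$ and $va$ in $\Lambda\setminus S$. Conversely, every such pair of currents contributes. Compared with the definition of $\mu_{x,u}(S)$, summing over the parts outside of $S$ gives $Z_{\Lambda\setminus S}(vz)Z_{\Lambda\setminus S}(va)$ instead of $Z_{\Lambda\setminus S}^2$.

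(ii) Decompose according to the cluster $S$ of $u$ in $m$ alone. The part outside of $S$ contributes $Z_{\Lambda\setminus S}(vz)\le G(v,z)Z_{\Lambda\setminus S}$. After this estimate, the sum over $S$ is at most $G(v,z)Z_\Lambda(xu)/Z$.

(iii) By Lemma~\ref{lem:switch}, the left hand side equals
\[
\frac1{Z^2}\sum_{\partial m=\emptyset,\ \partial n=xuva}\rho(m)\rho(n)\,\one\{u\nlr v\text{ in }m+n\}.
\]
If $u\nlr v$, then by parity exactly one of $x\lr u$ and $a\lr u$ holds. By Lemma~\ref{lem:switch} again, the terms with $x\lr u$ add up to $Z^{-1}\sum_{\partial m=xu}\rho(m)f_a^{uv}(m)$. This is $Y_{uv}(x,a)$, by (i) with $z=v$. The other terms give $Y_{uv}(a,x)$.
\end{proof}

Since $0\le Y_{uv}(x,a)\le G(x,u)G(v,a)$, part (iii) contains the Lebowitz inequality \cite{Lebowitz},
\begin{equation}\label{eq:lebowitz}
0\le\langle\sigma_x\sigma_a\sigma_u\sigma_v\rangle_\Lambda-G(x,a)G(u,v)\le G(x,u)G(v,a)+G(x,v)G(u,a).
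\end{equation}

We now come to the new part of the argument. The following lemma is the first entrance decomposition mentioned in the introduction.

\begin{lemma}\label{lem:entrance}
Let $H\subset\Lambda$, $x\in H$ and $a\in\Lambda$. Then
\[
\sum_{u\in H}\sum_{v\in\Lambda\setminus H}J_{uv}\sum_{m\in\cN_H,\ \partial m=xu}\rho(m)f_a^{uv}(m)\le Z_H\,G(x,a).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:switch}, the sum over $m$ equals
\[
\frac1Z\sum_{\substack{m\in\cN_H,\ \partial m=\emptyset\\ \partial n=xuva}}\rho(m)\rho(n)\,\one\{u\nlr v\text{ in }m+n\}\,\one\{x\lr u\text{ in }(m+n)|_H\}.
\]
In every nonzero term we have $n_{uv}=0$. Raising $n_{uv}$ to $1$ multiplies $\rho(n)$ by $J_{uv}$ and changes the sources of $n$ to $xa$. Call $(u,v)\in H\times(\Lambda\setminus H)$ an \emph{entrance} of a current $p$ if
\begin{itemize}
\item $p_{uv}=1$, and $u\nlr v$ once this value is set to zero, and
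\item $x\lr u$ in $p|_H$.
\end{itemize}
The left hand side of the lemma is then
\[
\frac1Z\sum_{\substack{m\in\cN_H,\ \partial m=\emptyset\\ \partial n=xa}}\rho(m)\rho(n)\,\#\{\text{entrances of }m+n\}.
\]
So it suffices to show that a current $p$ with $\partial p=xa$ has at most one entrance.

Let $(u,v)$ be an entrance. After setting $p_{uv}$ to zero, the sources are $xuva$, and the cluster of $u$ contains $x$ but not $v$. By parity it does not contain $a$. Hence every path from $x$ to $a$ in $p$ uses the pair $\{u,v\}$.

Suppose that there are two entrances, and fix a self-avoiding path from $x$ to $a$ in $p$. It uses both pairs, say $\{u_1,v_1\}$ before $\{u_2,v_2\}$. Thus $u_2$ is connected to $a$ without using $\{u_1,v_1\}$. Moreover, $x$ is connected to $u_2$ within $H$, and this connection does not use $\{u_1,v_1\}$ either, because $v_1\notin H$. We have found a path from $x$ to $a$ which avoids $\{u_1,v_1\}$, a contradiction.
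\end{proof}

We apply this with $\Lambda\setminus H$ being a cluster of two currents. The outcome is an inequality for three currents, valid for any ferromagnetic pair interaction.

\begin{proposition}\label{prop:three}
For all $x,a,b,z\in\Lambda$,
\[
\sum_{u\ne v}J_{uv}\,\nu^{uv}_{x,z}\big[f_a^{uv}f_b^{uv}\big]\le G(x,a)\,G(b,z),
\]
where the sum runs over ordered pairs.
\end{proposition}

\begin{proof}
Fix $(u,v)$. Write out $\nu^{uv}_{x,z}$ as a sum over $m$ and $f_b^{uv}$ as a sum over $n$. For a nonzero term, let $D$ be the cluster of $v$ in $m+n$ and put $H=\Lambda\setminus D$. Then $u,x\in H$, and by parity $b,z\in D$. Hence $m=m'+m''$ and $n=n'+n''$, where $m',n'\in\cN_D$, $m'',n''\in\cN_H$ and
\[
\partial m'=vz,\qquad\partial n'=vb,\qquad\partial m''=xu,\qquad\partial n''=\emptyset.
\]
Since $f^{uv}_a$ is a decreasing function of the current, $f_a^{uv}(m)\le f_a^{uv}(m'')$. After this estimate the four sums decouple. The sum over $n''$ gives $Z_H$. The sum over $m'$ and $n'$, subject to $D$ being a single cluster of $m'+n'$, is by Lemma~\ref{lem:switch} equal to
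\[
\Omega(D)=\sum_{\substack{m',n'\in\cN_D\\ \partial m'=\emptyset,\ \partial n'=bz}}\rho(m')\rho(n')\,\one\{D\text{ is a cluster of }m'+n'\}.
\]
The point is that $\Omega(D)$ does not depend on $v\in D$. Summing over $(u,v)$ and using Lemma~\ref{lem:entrance}, we obtain
\begin{align*}
\sum_{u\ne v}J_{uv}\nu^{uv}_{x,z}\big[f_a^{uv}f_b^{uv}\big]
&\le\sum_{\substack{D\ni b,z\\ D\not\ni x}}\frac{\Omega(D)Z_{H}}{Z^2}\sum_{u\in H}\sum_{v\in D}J_{uv}\sum_{\substack{m''\in\cN_H\\ \partial m''=xu}}\rho(m'')f^{uv}_a(m'')\\
&\le G(x,a)\sum_{D\ni b,z}\frac{\Omega(D)Z_{\Lambda\setminus D}^2}{Z^2}.
\end{align*}
The last sum is the decomposition of $Z^{-2}\sum_{\partial m=\emptyset,\,\partial n=bz}\rho(m)\rho(n)=G(b,z)$ according to the cluster of $b$.
\end{proof}

Next we turn Proposition~\ref{prop:three} into a bound on the fourth power of
\begin{equation}\label{eq:Y}
Y_{uv}=\sum_{x,a}Y_{uv}(x,a)=\sum_{S\not\ni v}\mu_u(S)\,\chi_{\Lambda\setminus S}(v),\qquad\text{where }\mu_u(S)=\sum_x\mu_{x,u}(S).
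\end{equation}

\begin{lemma}\label{lem:fourth}
Let $y\ge M$ and $\eta>0$. Suppose that for each $v\in\Lambda$ there is a function $\psi^v:\Lambda\to[0,\infty)$ with $\sum_o\psi^v(o)^2\le\eta$ and
\begin{equation}\label{eq:escape}
\chi_H(v)\le y\sum_oG_H(v,o)\,\psi^v(o)\qquad\text{for all }H\subset\Lambda\text{ with }v\in H.
\end{equation}
Then $\displaystyle\sum_{u\ne v}J_{uv}Y_{uv}^4\le\eta\,y^8\,|\Lambda|$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:basic}\,(i),
\[
Q_{uv}(o):=\sum_{x,z}\nu^{uv}_{x,z}[f_o^{uv}]=\sum_{S\not\ni v}\mu_u(S)\,\chi_{\Lambda\setminus S}(v)\,G_{\Lambda\setminus S}(v,o).
\]
The total mass of $\mu_u$ is $\chi_\Lambda(u)\le y$. The Cauchy--Schwarz inequality and \eqref{eq:escape} therefore give
\[
Y_{uv}^2\le y\sum_{S\not\ni v}\mu_u(S)\chi_{\Lambda\setminus S}(v)^2\le y^2\sum_oQ_{uv}(o)\psi^v(o),
\]
and hence $Y_{uv}^4\le\eta y^4\sum_oQ_{uv}(o)^2$. By Lemma~\ref{lem:basic}\,(ii), the measure $\sum_{x,z}\nu^{uv}_{x,z}$ has mass at most $y^2$. Using the Cauchy--Schwarz inequality for this measure, we find
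\[
Q_{uv}(o)^2\le y^2\sum_{x,z}\nu_{x,z}^{uv}\big[(f_o^{uv})^2\big].
\]
Proposition~\ref{prop:three} with $a=b=o$ now yields
\[
\sum_{u\ne v}J_{uv}Y_{uv}^4\le\eta y^6\sum_{o,x,z}G(x,o)G(o,z)\le\eta y^8|\Lambda|.\qedhere
\]
\end{proof}

It remains to find functions $\psi^v$ with small $\ell^2$-norm. This is the only step which uses the geometry of the line. It is a version of the Simon--Lieb inequality \cite{Simon,Lieb}, averaged over all length scales.

\begin{lemma}\label{lem:escape}
In the situation of Proposition~\ref{prop:chain}, the hypothesis of Lemma~\ref{lem:fourth} holds with $\eta=110/\cB_w(\lambda,y)$.
\end{lemma}

\begin{proof}
By translation we may take $v=0$. Let $0\in H\subset\Lambda$ and $\tau_{oo'}=\tanh J_{oo'}$. For an integer $\ell\ge0$, say that the pair $\{o,o'\}$ \emph{crosses} $\ell$ if exactly one of $|o|$ and $|o'|$ is at most $\ell$.

Let $|a|>\ell$. If the couplings of all pairs crossing $\ell$ are set to zero, then the correlation of $\sigma_0$ and $\sigma_a$ vanishes. We restore these couplings one at a time. Since $e^{J\sigma_o\sigma_{o'}}=\cosh J\,(1+\sigma_o\sigma_{o'}\tanh J)$, restoring $\{o,o'\}$ increases the correlation by
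\[
\tau_{oo'}\,\frac{\langle\sigma_0\sigma_a\sigma_o\sigma_{o'}\rangle-\langle\sigma_0\sigma_a\rangle\langle\sigma_o\sigma_{o'}\rangle}{1+\tau_{oo'}\langle\sigma_o\sigma_{o'}\rangle},
\]
where the expectations are taken before this step. By \eqref{eq:lebowitz} and Griffiths' inequalities, this is at most $\tau_{oo'}(G_H(0,o)G_H(o',a)+G_H(0,o')G_H(o,a))$. Sum over the crossing pairs and over $|a|>\ell$, use $\chi_H\le y$, and add the terms with $|a|\le\ell$. This shows that \eqref{eq:escape} holds for the function
\[
\phi_\ell(o)=\frac{\one\{|o|\le\ell\}}{y}+\sum_{o'\in\Z}\tau_{oo'}\one\{\{o,o'\}\text{ crosses }\ell\},\qquad o\in\Z.
\]
It then also holds for every convex combination of the $\phi_\ell$.

For an integer $L\ge1$, put $\psi_L=L^{-1}\sum_{\ell=0}^{L-1}\phi_\ell$. For real $L\ge 1$, put $\Theta(L)=1+\lambda\Phi_w(L)+L/y$. We have $\tau_{oo'}\le1$ for nearest neighbors, and $\tau_{oo'}\le\lambda w_{|o-o'|}$ for all other pairs. A given pair at distance $k$ crosses at most $\min\{k,L\}$ of the numbers $0,\dots,L-1$. A given $\ell<L$ is crossed by at most $2\min\{k,2\ell+1\}\le4\min\{k,L\}$ pairs at distance $k$. It follows that
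\begin{equation}\label{eq:norms}
\|\psi_L\|_\infty\le\frac{2\Theta(L)}L,\qquad\|\psi_L\|_1\le8\Theta(L).
\end{equation}

Let $\beta_j=2^{j/2}/\Theta(2^j)$ for $j\ge0$, and $B=\sum_j\beta_j^2$. This sum is finite because $\Theta(L)\ge L/y$. Since $\Theta$ is increasing, $B\ge\cB_w(\lambda,y)$. We choose the convex combination $\psi=B^{-1}\sum_j\beta_j^2\psi_{2^j}$. For $i\le j$, the bounds \eqref{eq:norms} give
\[
\beta_i^2\beta_j^2\sum_o\psi_{2^i}(o)\psi_{2^j}(o)\le16\,\beta_i^2\beta_j^2\,\Theta(2^i)\Theta(2^j)2^{-j}=16\,\beta_i\beta_j2^{-(j-i)/2}.
\]
Therefore
\[
\|\psi\|_2^2\le\frac{32}{B^2}\sum_{r\ge0}2^{-r/2}\sum_{i\ge0}\beta_i\beta_{i+r}\le\frac{32}{(1-2^{-1/2})B}\le\frac{110}{\cB_w(\lambda,y)}.\qedhere
\]
\end{proof}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:chain}}]
By Lemma~\ref{lem:basic}\,(iii), the covariance of $\sigma_u\sigma_v$ and $(\sum_x\sigma_x)^2$ equals $2Y_{uv}$. In particular $Y_{uv}=Y_{vu}$, and
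\[
\frac{dV}{d\lambda}=\sum_{u\ne v}w_{|u-v|}Y_{uv},
\]
with a sum over ordered pairs. We use H\"older's inequality, the bound $\lambda w_{|u-v|}\le J_{uv}$, and Lemmas~\ref{lem:fourth} and~\ref{lem:escape}. This gives
\[
\frac{dV}{d\lambda}\le\big(2\|w\||\Lambda|\big)^{3/4}\Big(\frac1\lambda\sum_{u\ne v}J_{uv}Y_{uv}^4\Big)^{1/4}
\le880^{1/4}\,|\Lambda|\,\frac{\|w\|^{3/4}\,y^2}{\lambda^{1/4}\,\cB_w(\lambda,y)^{1/4}}.
\]
The claim follows from $880<6^4$.
\end{proof}

We will also use the classical mean-field bound, see for example \cite{Aiz}. By \eqref{eq:lebowitz}, the $\lambda$-derivative of each $\chi_\Lambda(x)$ is at most $2\|w\|M^2$. So the locally Lipschitz function $M$ satisfies $M'\le2\|w\|M^2$ almost everywhere, and hence
\begin{equation}\label{eq:mf}
\frac1{M(\lambda_2)}\ge\frac1{M(\lambda_1)}-2\|w\|(\lambda_2-\lambda_1)\qquad\text{for }0\le\lambda_1<\lambda_2.
\end{equation}

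\section{Passage to the Continuum}\label{sec:cont}

In this section we transfer Proposition~\ref{prop:chain} and \eqref{eq:mf} to the model \eqref{eq:model}.

\begin{proposition}\label{prop:cont}
The limit $\chi(\lambda)$ in \eqref{eq:chi} exists in $[1,\infty]$, is nondecreasing in $\lambda$, and $\chi(0)=1$. For $0\le\lambda_1<\lambda_2$,
\begin{equation}\label{eq:mfc}
\frac1{\chi(\lambda_2)}\ge\frac1{\chi(\lambda_1)}-2\|W\|_1(\lambda_2-\lambda_1).
\end{equation}
For $0<\lambda_1<\lambda_2<\lambda_c$,
\begin{equation}\label{eq:diffc}
\frac{\chi(\lambda_2)-\chi(\lambda_1)}{\lambda_2-\lambda_1}\le6\,\|W\|_1^{3/4}\lambda_1^{-1/4}\,\frac{\chi(\lambda_2)^2}{\cB(\lambda_2,\chi(\lambda_2))^{1/4}}.
\end{equation}
\end{proposition}

That the model is a limit of Ising chains with growing nearest neighbor coupling is shown in \cite{SD,HHSb}. For our purposes it is enough to sample the path. For a compact interval $I$ and $\delta>0$, let $\Lambda_\delta(I)=\{i\in\Z:\delta i\in I\}$. Let $\langle\cdot\rangle^\delta_{\lambda,I}$ be the Ising expectation on this set with couplings \eqref{eq:J}, where
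\begin{equation}\label{eq:disc}
\tanh K=e^{-2\delta},\qquad w_k=2\delta^2W(\delta k)\,\one\{\delta k\le|I|\}.
\end{equation}
The indicator does not affect the couplings inside $\Lambda_\delta(I)$.

\begin{lemma}\label{lem:sample}
Let $F_\delta$ be uniformly bounded functions on $\{-1,1\}^{\Lambda_\delta(I)}$. Assume that $F_\delta\big((X(\delta i))_i\big)$ converges almost surely to a random variable $F$ as $\delta\downarrow0$. Then $\langle F_\delta\rangle^\delta_{\lambda,I}\to\langle F\rangle_{\lambda,I}$.
\end{lemma}

\begin{proof}
The sequence $(X(\delta i))_i$ is a stationary, sign symmetric Markov chain whose neighboring entries have correlation $e^{-2\delta}$. Its law is thus the nearest neighbor Ising measure with coupling $K$. So $\langle\cdot\rangle^\delta_{\lambda,I}$ describes the sampled path after reweighting with $e^{\lambda U_I^\delta}$, where
\[
U_I^\delta=\delta^2\sum_{i\ne j\in\Lambda_\delta(I)}W(\delta i-\delta j)X(\delta i)X(\delta j).
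\]
Almost surely $X$ has finitely many jumps in $I$. Since $W$ is continuous, the Riemann sums $U_I^\delta$ converge to $U_I$ almost surely and boundedly. The claim follows by dominated convergence.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:cont}}]
The process $X$ is almost surely continuous at any fixed time. By Lemma~\ref{lem:sample} and Griffiths' inequalities, $\langle X(t)X(t')\rangle_{\lambda,I}$ is therefore nonnegative and increasing in $\lambda$ and $I$. Let $G_\lambda(t)=\sup_I\langle X(0)X(t)\rangle_{\lambda,I}$, the supremum being over intervals containing $0$ and $t$. By translation invariance, for $0<R<T$,
\[
\frac{T-R}T\int_{-R}^R\langle X(0)X(t)\rangle_{\lambda,[-R,R]}\,dt\le\chi_T(\lambda)\le\int_\R G_\lambda(t)\,dt.
\]
Hence $\chi(\lambda)$ exists and equals $\int_\R G_\lambda$. It is nondecreasing, and $G_0(t)=e^{-2|t|}$ gives $\chi(0)=1$.

Now fix $T$ and consider the chain $\Lambda=\Lambda_\delta([-T,T])$ with the couplings \eqref{eq:disc}. By Lemma~\ref{lem:sample},
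\begin{equation}\label{eq:limV}
\lim_{\delta\downarrow0}\frac{\delta V(\lambda)}{|\Lambda|}=\chi_T(\lambda).
\end{equation}
For $x\in\Lambda$ we have $\Lambda-x\subset\Lambda_\delta([-2T,2T])$. Griffiths' inequalities and Lemma~\ref{lem:sample} then give
\begin{equation}\label{eq:limM}
\limsup_{\delta\downarrow0}\delta M(\lambda)\le\int_{-2T}^{2T}\langle X(0)X(t)\rangle_{\lambda,[-2T,2T]}\,dt\le\chi(\lambda).
\end{equation}
Convergence of Riemann sums on $[0,2T]$ shows that
\begin{equation}\label{eq:limw}
\lim_{\delta\downarrow0}\frac{\|w\|}\delta\le\|W\|_1,\qquad\lim_{\delta\downarrow0}\Phi_w(L/\delta)\le\Phi(L)\quad\text{for every }L>0.
\end{equation}
By a change of variables and Fatou's lemma, it follows that for every $y>0$
\begin{equation}\label{eq:limB}
\liminf_{\delta\downarrow0}\delta\,\cB_w(\lambda,y/\delta)=\liminf_{\delta\downarrow0}\int_\delta^\infty\frac{dL}{(1+\lambda\Phi_w(L/\delta)+L/y)^2}\ge\cB(\lambda,y).
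\end{equation}

To prove \eqref{eq:mfc}, divide \eqref{eq:mf} by $\delta$ and use $M(\lambda_2)\ge V(\lambda_2)/|\Lambda|$. By \eqref{eq:limV}--\eqref{eq:limw}, we obtain \eqref{eq:mfc} with $\chi_T(\lambda_2)$ on the left hand side. Then let $T\to\infty$.

To prove \eqref{eq:diffc}, let $y>\chi(\lambda_2)$. By \eqref{eq:limM}, for small $\delta$ we have $M(\lambda)\le y/\delta$ for all $\lambda\le\lambda_2$. We integrate Proposition~\ref{prop:chain} over $[\lambda_1,\lambda_2]$ and use that $\cB_w$ decreases in $\lambda$. This gives
\[
\frac{\delta\,(V(\lambda_2)-V(\lambda_1))}{|\Lambda|\,(\lambda_2-\lambda_1)}\le6\Big(\frac{\|w\|}\delta\Big)^{3/4}\lambda_1^{-1/4}\,\frac{y^2}{\big(\delta\,\cB_w(\lambda_2,y/\delta)\big)^{1/4}}.
\]
Let $\delta\downarrow0$, using \eqref{eq:limV}, \eqref{eq:limw} and \eqref{eq:limB}. Then let $T\to\infty$ and finally $y\downarrow\chi(\lambda_2)$. In the last step we use that $\cB(\lambda_2,y)$ increases in $y$.
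\end{proof}

\section{Proof of the Main Results}\label{sec:proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:general}}]
Fix $\lambda\in(0,\lambda_c)$. Applying \eqref{eq:mfc} with $\lambda_1=\lambda$ and $\lambda_2\downarrow\lambda_c$, we get
\begin{equation}\label{eq:classical}
\chi(\lambda)\ge\frac1{2\|W\|_1(\lambda_c-\lambda)}.
\end{equation}
In particular, $\chi$ tends to infinity at $\lambda_c$. Put
\[
A=6\,\|W\|_1^{3/4}\lambda^{-1/4}\,\cB(\lambda_c,\chi(\lambda))^{-1/4}.
\]
The function $\cB$ decreases in its first argument and increases in its second. So \eqref{eq:diffc} implies
\[
0\le\chi(\lambda_2)-\chi(\lambda_1)\le A\,\chi(\lambda_2)^2(\lambda_2-\lambda_1)\qquad\text{for }\lambda\le\lambda_1<\lambda_2<\lambda_c.
\]
Thus $\chi$ is locally Lipschitz on $[\lambda,\lambda_c)$, and $-(1/\chi)'\le A$ almost everywhere on this interval. Integrating up to $\lambda_c$ gives $1/\chi(\lambda)\le A(\lambda_c-\lambda)$, which is \eqref{eq:general}.

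If $\int_0^\infty(1+\Phi(L))^{-2}dL=\infty$, then $\cB(\lambda_c,y)\to\infty$ as $y\to\infty$ by monotone convergence. The last statement of the theorem now follows from \eqref{eq:general} and \eqref{eq:classical}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:power}}]
In this proof, $c$ and $C$ denote positive constants which depend only on $W$ and $s$. The decay assumption gives $\Phi(L)\le CL^{1-s}$ for $L\ge1$. If $y\ge1$ and $1\le L\le2y^{1/s}$, then also $L/y\le2L^{1-s}$. Hence
\[
\cB(\lambda_c,y)\ge c\int_1^{2y^{1/s}}L^{2s-2}\,dL\ge
\begin{cases}c\,y^{(2s-1)/s}&\text{if }s>\frac12,\\ c\ln(2y^2)&\text{if }s=\frac12.\end{cases}
\]
Let $\lambda\in[\lambda_c/2,\lambda_c)$. For $s>1/2$, inequality \eqref{eq:general} yields $(\lambda_c-\lambda)\chi(\lambda)\ge c\,\chi(\lambda)^{(2s-1)/(4s)}$, that is,
\[
\chi(\lambda)^{\frac{1+2s}{4s}}\ge\frac{c}{\lambda_c-\lambda}.
\]
For $s=1/2$, it yields $(\lambda_c-\lambda)\chi(\lambda)\ge c\,(\ln(2\chi(\lambda)^2))^{1/4}$. By \eqref{eq:classical} and $\chi\ge1$, the logarithm is at least $c\ln(\lambda_c/(\lambda_c-\lambda))$.
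\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:lattice}}]
Take $\Lambda=\{-N,\dots,N\}$. Griffiths' inequalities and translation invariance give $M(\lambda)\le\chi(\lambda)$ and $V(\lambda)/|\Lambda|\to\chi(\lambda)$ as $N\to\infty$. So \eqref{eq:mf} and Proposition~\ref{prop:chain}, with $y=\chi(\lambda_2)$, imply \eqref{eq:mfc} and \eqref{eq:diffc} with $\|w\|$ and $\cB_w$ in place of $\|W\|_1$ and $\cB$. Moreover, $\chi$ is nondecreasing and $1\le\chi(0)<\infty$. The two preceding proofs now apply without further change.
\end{proof}

\end{document}
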